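\documentclass{amsart}
\usepackage{amssymb}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Real}{{\mathbb R}}
\newcommand{\Complex}{{\mathbb C}}
\newcommand{\mcv}{{\mathcal V}}
\newcommand{\mcs}{{\mathcal S}}
\newcommand{\mcx}{{\mathcal X}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\title[Wannier--Stark ladders]{Wannier--Stark ladders can be prescribed and need not exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider a one-dimensional crystal in a constant electric field of any given strength. We show that the real-analytic periodic potentials with no resonances are dense among all smooth ones, and so are those with any prescribed set of resonance ladders. These results follow from a solution of the inverse spectral problem for this operator.
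\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the resonances of a crystal in a constant electric field. We show that an arbitrarily small change of the crystal potential can remove all of them, or move them to any positions compatible with periodicity.

Let $F,a>0$, let $V$ be a smooth real function of period $a$, and let
$$H=-\frac{d^2}{dx^2}+Fx+V(x)\quad\text{on } L^2(\Real).$$
For $\Im E>0$ we regard $R_V(E)=(H-E)^{-1}$ as a map from $L^2_{\rm comp}(\Real)$ to $L^2_{\rm loc}(\Real)$. If it continues meromorphically across the real axis, its poles are the {\em resonances}, and the multiplicity of a resonance is the order of the pole. Translation by $a$ conjugates $H$ to $H+Fa$, so resonances come in {\em ladders} $E_0+Fa{\mathbb Z}$.

The ladders were predicted by Wannier \cite{wannier}, and their existence was long disputed; see \cite{zak, a-f}. Herbst and Howland \cite{h-h} gave a rigorous definition for analytic $V$, without proving existence. Existence has since been established for weak fields, for strong fields and in the semiclassical limit, under various hypotheses. These results leave open whether every nonconstant real-analytic $V$ has a ladder at every field strength. The answer is no.

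By a {\em ladder set} we mean a possibly empty set $\Lambda\subset\{\Im E<0\}$, with finite multiplicities, which is invariant under $E\mapsto E+Fa$ and has no accumulation point in $\Complex$.

\begin{thm}\label{thm:main}
Let $F,a>0$, let $\Lambda$ be a ladder set, and let $V_0$ be a smooth real function of period $a$. There are real, real-analytic potentials $V_n$ of period $a$, converging to $V_0$ in $C^\infty$, such that each $R_{V_n}$ continues meromorphically to $\Complex$ and has $\Lambda$ as its set of poles, with multiplicities. If $V_0$ is real-analytic, the $V_n$ can be chosen to converge uniformly on a strip about the real axis.
\end{thm}

For $\Lambda=\emptyset$ the resolvents $R_{V_n}$ are entire. There is no smallness assumption on $V_0$. For example, $V_0$ may be a deep lattice in a weak field, whose resonances are exponentially close to the real axis.

Complex translation of a potential analytic in a strip only reaches resonances in a strip of the same width. In our examples the resolvent continues to the whole plane, and the strip of analyticity can be as wide as we please.

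\begin{thm}\label{thm:strip}
Let $F,a,\beta>0$. There is a nonconstant real potential $V$ of period $a$, holomorphic for $|\Im x|<\beta$, such that $R_V$ continues to an entire function.
\end{thm}

We do not know whether $V$ can itself be entire, and we prove nothing about that case.

Both theorems are consequences of the next one, which describes all resonance-free potentials. By scaling we may take $F=1$. Let $\mcv$ be the set of smooth real functions of period $a$ and mean zero. Let $\mcs$ be the set of smooth positive functions $\rho$ of period $a$ with $\int_0^a\log\rho=0$.

For $V\in\mcv$, let $\psi(x,E)$ be the solution of $(H-E)\psi=0$ with $\psi(x,E)/\Ai(x-E)\to1$ as $x\to+\infty$, and set
$$\hat f(E)=\int f(x)\psi(x,E)\,dx.$$
As we recall in Section \ref{s:prelim}, there is a function $\rho_V$, the {\em spectral density}, such that every $f\in L^2_{\rm comp}(\Real)$ has spectral measure $|\hat f(E)|^2\rho_V(E)\,dE$.

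\begin{thm}\label{thm:inverse}
Let $F=1$.
\begin{enumerate}
\item The map $V\mapsto\rho_V$ is a bijection from $\mcv$ onto $\mcs$. Its inverse is continuous in the $C^\infty$ topologies.
\item The following are equivalent: $V$ is real-analytic; $\rho_V$ is real-analytic; $R_V$ continues meromorphically to $\{\Im E>-\beta\}$ for some $\beta>0$.
\item $R_V$ continues meromorphically to $\Complex$ if and only if $\rho_V$ does. In that case the resonances are the poles of $\rho_V$ in the lower half-plane, with multiplicities.
\end{enumerate}
\end{thm}

Thus $R_V$ is entire exactly when $\rho_V$ is entire. Part (2) shows that, among smooth potentials, analyticity is necessary for continuing the resolvent across the whole real axis.

In Section \ref{s:inverse} we prove Theorem \ref{thm:inverse}, with a formula for $V$ in terms of $\rho_V$. Theorems \ref{thm:main} and \ref{thm:strip} are proved in Section \ref{s:ladders}. In Section \ref{s:translation} we check that our resonances agree with those defined by complex translation.

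Agler and Froese \cite{a-f} proved that ladders exist for trigonometric polynomials in a strong field. For semiclassical results see \cite{b-g, c-h}, and for weak fields \cite{b-d, g-m-s}. The closest result to ours is that of Sacchetti \cite{sacchetti}, who fixes a potential analytic in a strip and proves existence when $F$ is small enough. Theorem \ref{thm:main} shows that ``small enough'' cannot be uniform on any $C^\infty$ neighbourhood of the potential. Fedotov and Klopp \cite{f-k} study the ladders far from the real axis for a cosine potential.

Inverse scattering for {\em decaying} perturbations of the Stark operator is developed in \cite{c-d, k-k, i-s}. Our construction is of Gelfand--Levitan type. For periodic $\rho$ the Gelfand--Levitan operator is not a compact perturbation of the identity, and we work with reproducing kernels instead, in the spirit of de Branges' theory; see \cite{remling}. The algebra in the first half of the proof of Lemma \ref{l:ode} is familiar from the study of deformed Airy kernels \cite{t-w, a-c-q, c-c-r}. Our uniqueness proof adapts Bennewitz's argument \cite{bennewitz}, as extended to singular endpoints in \cite{k-s-t}.

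\section{Preliminaries and notation}\label{s:prelim}

The substitution $x\mapsto F^{-1/3}x$ turns $H$ into $F^{2/3}$ times an operator of the same form with field $1$ and period $F^{1/3}a$. So from now on $F=1$, and $a$ is arbitrary. Since $x+V\geq-C(1+|x|)$, the operator $H$ is in the limit point case at both ends and is essentially self-adjoint on $C_c^\infty(\Real)$.

We write $b=2\pi/a$, $z=x-E$ and $W(u,v)=uv'-u'v$. Primes on solutions denote derivatives in $x$. The constants $C,c>0$ may vary between formulas.

Let $\mcx$ be the Banach space of complex-valued $C^2$ functions of period $a$ and mean zero. For $V\in\mcx$ we consider
\begin{equation}\label{eq:ode}
u''=(z+V(x))u.
\end{equation}
Given $r>0$ and $0<\delta<\pi/4$, let
$$\Omega_+=\{|z|\geq r,\ |\arg z|\leq\pi-\delta\},\qquad \Omega_-=\{\Re z\leq-r,\ \Im z\leq0\}.$$
On $\Omega_-$ we take $-\pi\leq\arg z<-\pi/2$. The following lemma is a form of the Liouville--Green approximation \cite[Chapter 6]{olver}.

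\begin{lemma}\label{l:lg}
For $V\in\mcx$, equation (\ref{eq:ode}) has solutions $u_+(x,E;V)$, $E\in\Complex$, and $u_-(x,E;V)$, $\Im E\geq0$, such that
\begin{equation}\label{eq:asym}
\begin{aligned}
u_\pm&=z^{-1/4}e^{\mp\frac23z^{3/2}}\big(1+O(|z|^{-1/2})\big),\\
u_\pm'&=\mp z^{1/4}e^{\mp\frac23z^{3/2}}\big(1+O(|z|^{-1/2})\big)
\end{aligned}
\end{equation}
for $z\in\Omega_\pm$, when $r$ is large. The radius $r$ and the implied constants depend only on $a$, $\delta$ and a bound for $\|V\|_{C^2}$.

The functions $u_+,u_+'$ are holomorphic in $(E,V)$. The functions $u_-,u_-'$ are continuous in $(E,V)$, holomorphic in $V$, and holomorphic in $(E,V)$ where $\Im E>0$. For real $t$,
\begin{equation}\label{eq:cov}
u_\pm(x,E;V(\cdot+t))=u_\pm(x+t,E+t;V).
\end{equation}
\end{lemma}

\begin{proof}
Suppose $x-E\in\Omega_\pm$, and let $I_x$ be the half-line between $x$ and $\pm\infty$. For $y\in I_x$ we have $|y-E|\geq c(|z|+|y-x|)$ and $\Re(y-E)^{1/2}\geq0$. In particular
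\begin{equation}\label{eq:tail}
\int_{I_x}|y-E|^{-3/2}dy=O(|z|^{-1/2}).
\end{equation}
Set $p=z^{1/2}(1+V/z)^{1/2}$, so that $p=z^{1/2}+\frac12Vz^{-1/2}+O(|z|^{-3/2})$, and set
$$\Theta(x)=\frac23z^{3/2}-\int_x^{\pm\infty}\big(p(y)-(y-E)^{1/2}\big)\,dy.$$
Since $V$ has a bounded primitive, an integration by parts and (\ref{eq:tail}) show that this integral converges and is $O(|z|^{-1/2})$. We have $\Theta'=p$. Also $\Re z^{3/2}$ is nondecreasing in $x$, so $e^{\mp2(\Theta(y)-\Theta(x))}$ is bounded for $y\in I_x$.

The function $\phi=p^{-1/2}e^{\mp\Theta}$ satisfies $\phi''=(z+V+\omega)\phi$, where $\omega=p^{1/2}(p^{-1/2})''=O(|z|^{-1})$. Therefore $u_\pm=\phi v$ solves (\ref{eq:ode}) if
$$v(x)=1-\int_{I_x}\frac{\omega(y)}{2p(y)}\Big(1-e^{\mp2(\Theta(y)-\Theta(x))}\Big)v(y)\,dy.$$
The kernel is $O(|y-E|^{-3/2})$. By (\ref{eq:tail}), iteration gives a unique bounded solution, with $v=1+O(|z|^{-1/2})$. Differentiating the equation gives $v'=O(1)$, and (\ref{eq:asym}) follows.

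We extend $u_\pm$ to all real $x$ by (\ref{eq:ode}). The iteration converges locally uniformly in $(E,V)$, which gives the stated dependence on parameters. Uniqueness of $v$ gives (\ref{eq:cov}).
\end{proof}

Let
$$\psi=\frac{u_+}{2\sqrt\pi},\qquad \eta=u_-,\qquad D(E)=D(E;V)=W(\psi,\eta).$$
By the asymptotics of the Airy function,
\begin{equation}\label{eq:ratio}
\psi(x,E)/\Ai(x-E)=1+O(|z|^{-1/2}),\qquad z\in\Omega_+,
\end{equation}
so this is the solution $\psi$ of the introduction. If $V$ is real, then $\psi(x,\overline E)=\overline{\psi(x,E)}$. If $\Im E>0$, then $\eta$ and $\eta'$ are $O(e^{-c\sqrt{|x|}})$ as $x\to-\infty$.

\begin{lemma}\label{l:direct}
Let $V\in\mcv$. Then $D(E)\neq0$ for $\Im E\geq0$, and $\rho_V=1/(\pi|D|^2)$ on $\Real$. For real $E$,
\begin{equation}\label{eq:im}
\Im\frac{\eta(x,E)}{D(E)}=\pi\rho_V(E)\psi(x,E).
\end{equation}
Moreover $\rho_V\in\mcs$, and $\rho_V$ is real-analytic if $V$ is.
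\end{lemma}

\begin{proof}
A zero of $D$ with $\Im E>0$ would be a nonreal eigenvalue of $H$. For real $E$, (\ref{eq:asym}) gives $W(\overline\eta,\eta)=-2i$. Since $\psi$ is real, it follows that
$$2i\psi=\overline D\eta-D\overline\eta.$$
Thus $D\neq0$, and (\ref{eq:im}) holds with $\rho_V=1/(\pi|D|^2)$.

The kernel of $R_V(E)$ is symmetric and equals
$$G(x,y;E)=\eta(x,E)\psi(y,E)/D(E)\quad\text{for }x\leq y.$$
It is continuous up to the real axis, where $\Im G=\pi\rho_V\psi(x,E)\psi(y,E)$. By Stone's formula, $\rho_V$ is the spectral density.

By (\ref{eq:cov}), $D$ has period $a$, and $D(E;V)=D(0;V(\cdot+E))$ for real $E$. The function $D(0;\cdot)$ is holomorphic on $\mcx$. The curve $E\mapsto V(\cdot+E)$ in $\mcx$ is smooth, and it is real-analytic if $V$ is. So the same holds for $D|_\Real$ and for $\rho_V$.

Finally, evaluate the Wronskian at $x=\Re E-\Im E$. When $\Im E$ is large, $z\in\Omega_+\cap\Omega_-$, and (\ref{eq:asym}) shows that $D(E)\to\pi^{-1/2}$ as $\Im E\to\infty$. So $D$ is a holomorphic function of $w=e^{ibE}$ in the unit disc, continuous and nonzero in the closed disc, with value $\pi^{-1/2}$ at $w=0$. The mean value property of $\log|D|$ gives $\int_0^a\log\rho_V=0$.
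\end{proof}

\begin{lemma}\label{l:poles}
Let $V\in\mcv$ and $0<\beta\leq\infty$. Then $R_V$ continues meromorphically to $\{\Im E>-\beta\}$ if and only if $\rho_V$ continues meromorphically to $\{|\Im E|<\beta\}$. In that case neither has real poles, and they have the same poles, with the same orders, in $\{-\beta<\Im E<0\}$.
\end{lemma}

\begin{proof}
Suppose $\rho_V$ continues. For $-\beta<\Im E\leq0$ consider the kernel
\begin{equation}\label{eq:cont}
\overline{G(x,y;\overline E)}+2\pi i\,\rho_V(E)\psi(x,E)\psi(y,E).
\end{equation}
It equals $G(x,y;E)$ for real $E$, so by Morera's theorem it continues $G$. The first term is holomorphic for $\Im E<0$, and $\psi(\cdot,E)\not\equiv0$ for every $E$. This gives the statement about poles.

Conversely, suppose $R_V$ continues. Choose a real $f\in C_c^\infty(\Real)$ with $\hat f\not\equiv0$. Then
$$\frac1{2\pi i\hat f(E)^2}\int f\cdot\big(R_V(E)f-(H-E)^{-1}f\big)\,dx$$
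is meromorphic for $-\beta<\Im E<0$. Its boundary values are $\rho_V$ away from the real zeros of $\hat f$. For each real point we can choose $f$ with $\hat f\neq0$ there, so Schwarz reflection continues $\rho_V$ to the strip.
\end{proof}

\section{Proof of Theorem \ref{thm:inverse}}\label{s:inverse}

We first show that $\rho_V$ determines $V$. We then construct a potential with any given density.

\begin{lemma}\label{l:unique}
If $V_1,V_2\in\mcv$ and $\rho_{V_1}=\rho_{V_2}$, then $V_1=V_2$.
\end{lemma}

\begin{proof}
We attach the subscript $j$ to objects associated with $V_j$. Fix $x$, and for $\Im E\geq0$ let
$$\Phi(E)=\frac{\eta_1(x,E)\psi_2(x,E)}{D_1(E)}-\frac{\eta_2(x,E)\psi_1(x,E)}{D_2(E)}.$$
By (\ref{eq:im}), $\Phi$ is real on $\Real$, so it extends by reflection to an entire function.

Let $\Im E>0$. Integration by parts gives
$$\Im(\psi_j'\overline\psi_j)(x)=\Im E\int_x^\infty|\psi_j|^2,\qquad \Im(\eta_j'\overline\eta_j)(x)=-\Im E\int_{-\infty}^x|\eta_j|^2.$$
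Hence $\psi_j$ and $\eta_j$ do not vanish, and
$$g_j=\frac{\eta_j\psi_j}{D_j}=\Big(\frac{\eta_j'}{\eta_j}-\frac{\psi_j'}{\psi_j}\Big)^{-1}$$
satisfies $\Im g_j>0$ and $|g_j|\leq1/\Im(\psi_j'/\psi_j)$. We have
\begin{equation}\label{eq:Phi}
\Phi=g_1\frac{\psi_2}{\psi_1}-g_2\frac{\psi_1}{\psi_2}.
\end{equation}
On each ray $\arg E=\theta\in(0,\pi)$, (\ref{eq:asym}) gives $\psi_1/\psi_2\to1$ and $\Im(\psi_j'/\psi_j)\to\infty$. So $\Phi\to0$ along every nonreal ray.

Next we bound the growth of $\Phi$. For large $|E|$, (\ref{eq:asym}) shows that $\psi_j$ and $\psi_j'$ are bounded at the point $2|E|$. Gronwall's inequality then gives $|\psi_j(x,E)|\leq Ce^{C|E|^2}$. By Jensen's formula,
$$\int_0^{2\pi}\big|\log|\psi_j(x,te^{i\theta})|\big|\,d\theta\leq Ct^2,\qquad t\geq1.$$
As $g_j$ is a Herglotz function, $|g_j(E)|\leq C(1+|E|^2)/\Im E$. Thus (\ref{eq:Phi}) gives $\int_0^{2\pi}\log^+|\Phi(te^{i\theta})|\,d\theta\leq Ct^2$, and $\Phi$ has order at most $2$. We apply the Phragm\'en--Lindel\"of principle in the eight sectors bounded by the rays $\arg E=(2k+1)\pi/8$. It shows that $\Phi$ is bounded, and hence $\Phi\equiv0$.

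So $\eta_1/(D_1\psi_1)=\eta_2/(D_2\psi_2)$ for all $x$ when $\Im E>0$. Differentiating in $x$ gives $\psi_1^{-2}=\psi_2^{-2}$. Then $\psi_1=\pm\psi_2$, and $V_1=V_2$ by (\ref{eq:ode}).
\end{proof}

For the construction, let $\rho$ be any smooth real function on $\Real$ which is bounded together with all its derivatives and has $\inf\rho>0$. We do not yet assume that $\rho$ is periodic.

On $L^2(0,\infty)$ we use the bilinear pairing $(f,g)=\int_0^\infty fg$. The functions
$$k_s(y)=\Ai(y+s),\qquad s\in\Complex,$$
form an entire family in $L^2(0,\infty)$. Since the Airy transform is unitary, $Jf(\lambda)=(f,k_{-\lambda})$ defines an isometry $J:L^2(0,\infty)\to L^2(\Real)$. Let
$$T_x=J^*\rho(\cdot+x)J,$$
where $\rho(\cdot+x)$ acts by multiplication. This operator is real and self-adjoint, with $\inf\rho\leq T_x\leq\sup\rho$. It is smooth in $x$ in operator norm, and $\partial_x^jT_x=J^*\rho^{(j)}(\cdot+x)J$. Define
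\begin{equation}\label{eq:K}
K_x(E,E')=(T_x^{-1}k_{x-E},k_{x-E'}),\qquad L_x(E,E')=-\partial_xK_x(E,E').
\end{equation}
These kernels are symmetric, smooth in $x$, entire in $E$ and $E'$, and real for real arguments. For real $\lambda$ we have $K_x(\lambda,E)=(JT_x^{-1}k_{x-E})(\lambda-x)$. This gives the reproducing property
\begin{equation}\label{eq:repro}
\int_\Real K_x(\lambda,E)K_x(\lambda,E')\rho(\lambda)\,d\lambda=K_x(E,E').
\end{equation}

\begin{lemma}\label{l:positive}
There is an $s_0$, depending only on bounds for $\rho$, $1/\rho$ and $|\rho'|$, such that $L_x(x-s,x-s)\geq\|k_s\|^2$ for all $x\in\Real$ and $s\geq s_0$.
\end{lemma}

\begin{proof}
For $t\geq1$ we have $\Ai'(t)/\Ai(t)=-\sqrt t+O(1)$ and $\Ai'(t)/\Ai(t)\leq-c$. The second estimate implies $\int_0^\infty yk_s(y)^2dy\leq C\|k_s\|^2$ for $s\geq1$. Since $\sqrt{y+s}-\sqrt s\leq\sqrt y$, the first then gives
$$\|\partial_sk_s+\sqrt s\,k_s\|\leq C\|k_s\|,\qquad s\geq1.$$
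Therefore
\begin{align*}
L_x(x-s,x-s)&=-2(T_x^{-1}k_s,\partial_sk_s)+\big((\partial_xT_x)T_x^{-1}k_s,T_x^{-1}k_s\big)\\
&\geq\Big(\frac{2\sqrt s}{\sup\rho}-\frac{2C}{\inf\rho}-\frac{\sup|\rho'|}{(\inf\rho)^2}\Big)\|k_s\|^2.\qedhere
\end{align*}
\end{proof}

We may now define
\begin{equation}\label{eq:V}
\varphi(x,E)=\frac{L_x(E,x-s_0)}{L_x(x-s_0,x-s_0)^{1/2}},\qquad
V(x)=\frac{\partial_x^2\varphi(x,E)}{\varphi(x,E)}\Big|_{E=x-s_0}-s_0.
\end{equation}
Since $\varphi(x,x-s_0)=L_x(x-s_0,x-s_0)^{1/2}>0$, the function $V$ is smooth and real.

\begin{lemma}\label{l:ode}
For all $x\in\Real$ and $E,E'\in\Complex$,
\begin{equation}\label{eq:identities}
L_x(E,E')=\varphi(x,E)\varphi(x,E'),\qquad \varphi''=(x+V-E)\varphi.
\end{equation}
\end{lemma}

\begin{proof}
By analyticity we may take $E,E'$ real. Suppose first that $\sigma=\rho-1$ has compact support. Let $A(E)=\Ai(x-E)$ and $B=\partial_xA$, and write $(f\otimes g)(E,E')=f(E)g(E')$. The kernel
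$$K^0(E,E')=\int_x^\infty\Ai(y-E)\Ai(y-E')\,dy$$
satisfies
\begin{equation}\label{eq:airy}
\partial_xK^0=-A\otimes A,\qquad (E-E')K^0=B\otimes A-A\otimes B.
\end{equation}

We regard $K=K_x$ and $K^0$ as integral operators on an arbitrary compact interval containing the support of $\sigma$. The identity $T_x^{-1}=I-J^*\sigma(\cdot+x)JT_x^{-1}$ and its transpose give
$$K+K^0\sigma K=K^0=K+K\sigma K^0.$$
In particular $(I-K\sigma)(I+K^0\sigma)=I$.

Let $\mathcal D$ denote either $\partial_x$ or the commutator with multiplication by $E$. Both are derivations annihilating $\sigma$. Applying $\mathcal D$ to $K+K^0\sigma K=K^0$, we obtain
$$\mathcal DK=(I-K\sigma)(\mathcal DK^0)(I-\sigma K).$$
With $u=(I-K\sigma)A$ and $v=(I-K\sigma)B$, (\ref{eq:airy}) becomes
$$\partial_xK=-u\otimes u,\qquad (E-E')K=v\otimes u-u\otimes v.$$
The first identity shows that $u'=v+u\int u\sigma A$, so we may replace $v$ by $u'$ in the second. Differentiating the result in $x$ gives
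\begin{equation}\label{eq:rankone}
\big(u''(E)+Eu(E)\big)u(E')=u(E)\big(u''(E')+E'u(E')\big).
\end{equation}
By Lemma \ref{l:positive}, $u(x,x-s_0)$ never vanishes, so it has constant sign. Hence $u=\pm\varphi$, with a sign independent of $x$ and $E$. Taking $E'=x-s_0$ in (\ref{eq:rankone}) completes the proof in this case.

In general, let $\rho_n(E)=1+\chi(E/n)(\rho(E)-1)$, where $\chi\in C_c^\infty(\Real;[0,1])$ equals $1$ near $0$. The $\rho_n$ have a common positive lower bound, and $\rho_n^{(j)}\to\rho^{(j)}$ pointwise and boundedly for each $j\geq0$. So one $s_0$ serves for $\rho$ and all the $\rho_n$.

For each $x$, the operators $\partial_x^jT_x$ and $T_x^{-1}$ built from $\rho_n$ are bounded uniformly in $n$ and converge strongly to those built from $\rho$. Thus every partial derivative of $K_x(E,E')$ in $(x,E,E')$ converges pointwise. The identities (\ref{eq:identities}) involve finitely many such derivatives. The only denominators are powers of $L_x(x-s_0,x-s_0)$, which is bounded below by Lemma \ref{l:positive}. So the identities pass to the limit.
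\end{proof}

\begin{lemma}\label{l:density}
If $\rho\in\mcs$, then the function $V$ in (\ref{eq:V}) belongs to $\mcv$, and $\rho_V=\rho$.
\end{lemma}

\begin{proof}
Since $T_{x+a}=T_x$, we have $K_{x+a}(E+a,E'+a)=K_x(E,E')$. So $V$ has period $a$. Let $m$ be its mean.

By (\ref{eq:K}), $K_x(E,E')\to0$ as $x\to+\infty$. Lemma \ref{l:ode} therefore gives
\begin{equation}\label{eq:Kint}
K_x(E,E')=\int_x^\infty\varphi(y,E)\varphi(y,E')\,dy.
\end{equation}
Taking $E'=\overline E$ and using the bounds on $T_x$, we find, for all $x\in\Real$ and $E\in\Complex$,
\begin{equation}\label{eq:compare}
\frac1{\sup\rho}\leq\frac{\int_x^\infty|\varphi(y,E)|^2dy}{\int_x^\infty|\Ai(y-E)|^2dy}\leq\frac1{\inf\rho}.
\end{equation}
So $\varphi(\cdot,E)$ is a nonzero solution which is square integrable at $+\infty$. Such a solution is unique up to a factor. Hence
$$\varphi(x,E)=\kappa(E)\psi(x,E-m;V-m)$$
for an entire function $\kappa$ without zeros. By (\ref{eq:ratio}),
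$$|\varphi(y,E)/\Ai(y-E)|\sim|\kappa(E)|e^{-m\sqrt y}\quad\text{as }y\to+\infty.$$
Comparing with (\ref{eq:compare}), we see that $m=0$ and that $\kappa$ is bounded. Thus $V\in\mcv$, and $\kappa$ is a nonzero real constant.

It remains to identify $\rho_V$. Fix $x$. For $f\in L^2(x,\infty)$ the integral $\hat f(E)$ converges, and convergence in $L^2(x,\infty)$ implies pointwise convergence of $\hat f$. So the identity $\int|\hat f|^2\rho_V=\|f\|^2$ extends to all such $f$.

For real $E$, let $f_E$ be the restriction of $\varphi(\cdot,E)$ to $(x,\infty)$. A function orthogonal to every $f_E$ has $\hat f\equiv0$ and so vanishes. Thus the $f_E$ span a dense subspace of $L^2(x,\infty)$. By (\ref{eq:Kint}), $\kappa\hat f_E=K_x(\cdot,E)$, and (\ref{eq:repro}) says that
$$\int_\Real\hat f_E\,\hat f_{E'}\,\kappa^2\rho\,d\lambda=\int_x^\infty f_Ef_{E'}\,dy.$$
It follows that $\int|\hat f|^2\kappa^2\rho=\|f\|^2$ for every $f\in L^2(x,\infty)$.

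As $x$ is arbitrary, $f\mapsto\hat f$ extends from $C_c^\infty(\Real)$ to an isometry $U$ of $L^2(\Real)$ into $L^2(\kappa^2\rho\,d\lambda)$. On $C_c^\infty(\Real)$ we have $UH=\lambda U$. By essential self-adjointness, $U(H-\zeta)^{-1}=(\lambda-\zeta)^{-1}U$ for nonreal $\zeta$. So each $f\in C_c^\infty(\Real)$ has spectral measure $|\hat f|^2\kappa^2\rho\,d\lambda$, and therefore $\rho_V=\kappa^2\rho$. Since $\rho_V$ and $\rho$ both belong to $\mcs$, we have $\kappa^2=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
By Lemmas \ref{l:direct}, \ref{l:unique} and \ref{l:density}, the map $V\mapsto\rho_V$ is a bijection from $\mcv$ onto $\mcs$, and (\ref{eq:V}) gives its inverse.

Suppose $\rho_n\to\rho$ in $C^\infty$, with $\rho_n,\rho\in\mcs$. We may use the same $s_0$ for all of them. The operators $\partial_x^jT_x$ and $T_x^{-1}$ converge in norm, uniformly in $x$. By (\ref{eq:V}) and Lemma \ref{l:positive}, the potentials converge in $C^\infty$. This proves (1).

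If $\rho\in\mcs$ is real-analytic, then $x\mapsto T_x$ is real-analytic in operator norm, so $V$ is real-analytic by (\ref{eq:V}). The converse is in Lemma \ref{l:direct}. The rest of (2), and (3), follow from Lemma \ref{l:poles}.
\end{proof}

\section{Prescribing and removing the ladders}\label{s:ladders}

In this section we prove Theorems \ref{thm:main} and \ref{thm:strip}. We write $V[\rho]$ for the potential in $\mcv$ with spectral density $\rho\in\mcs$. We shall need a version in complex strips of the continuity in Theorem \ref{thm:inverse}.

\begin{lemma}\label{l:strip}
Suppose $\rho_n,\rho\in\mcs$ are holomorphic for $|\Im E|<\beta$, and $\rho_n\to\rho$ uniformly there. Then there is a $\beta'>0$ such that, for large $n$, the functions $V[\rho_n]$ are holomorphic for $|\Im x|<\beta'$, and they converge to $V[\rho]$ uniformly there. If $\rho=1$, any $\beta'<\beta$ will do.
\end{lemma}

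\begin{proof}
Fix a common $s_0$. For each of the densities, $T_x$ is holomorphic and periodic in $|\Im x|<\beta$, and these operators converge in norm as $n\to\infty$.

Choose $0<\beta''<\beta$ so that, for the density $\rho$, the operator $T_x$ is invertible and $\Re L_x(x-s_0,x-s_0)>0$ when $|\Im x|\leq\beta''$. This is possible by Lemma \ref{l:positive} and periodicity. If $\rho=1$, then $T_x=I$ and $L_x(x-s_0,x-s_0)=\Ai(s_0)^2$, so any $\beta''<\beta$ may be used.

By periodicity and compactness, both conditions hold for $\rho_n$ when $n$ is large. Then (\ref{eq:V}) defines holomorphic functions on $|\Im x|<\beta''$, which converge uniformly on every smaller strip.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Adding a real constant to the potential translates the resonances by that constant. So we may assume $V_0\in\mcv$.

Under $E\mapsto e^{ibE}$, the ladders of $\Lambda$ correspond to points of $\{|w|>1\}$ with no accumulation point in $\Complex$. By Weierstrass' theorem there is an entire function $P$ with exactly these zeros, with the given multiplicities. If $\Lambda$ is empty we take $P=1$. Let
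$$Q(E)=P(e^{ibE})\,\overline{P(e^{ib\overline E})}.$$
Then $Q$ is entire, has period $a$, and is positive on $\Real$. The second factor does not vanish for $\Im E\leq0$, so the zeros of $Q$ in the lower half-plane are exactly $\Lambda$, with multiplicities.

Let $h_n$ be the $n$th symmetric partial sum of the Fourier series of the smooth real function $h=\log(Q\rho_{V_0})$, and set
$$\rho_n=e^{h_n}/Q,\qquad V_n=V[\rho_n].$$
Since $h_n$ and $h$ have the same mean, $\rho_n\in\mcs$. Moreover $\rho_n\to\rho_{V_0}$ in $C^\infty$. Each $\rho_n$ is meromorphic in $\Complex$, and its poles in the lower half-plane are exactly $\Lambda$. By Theorem \ref{thm:inverse}, $V_n$ is real-analytic, $R_{V_n}$ continues meromorphically to $\Complex$ with poles $\Lambda$, and $V_n\to V[\rho_{V_0}]=V_0$ in $C^\infty$.

If $V_0$ is real-analytic, so is $h$. Then $\rho_n\to\rho_{V_0}$ uniformly on some strip. Lemma \ref{l:strip} gives the last assertion, after we discard finitely many $n$.
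\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strip}]
Let $\rho_n(E)=\exp(n^{-1}\cos bE)$. These functions belong to $\mcs$ and are entire, so $R_{V[\rho_n]}$ is entire. They converge to $1$ uniformly on every strip. By Lemma \ref{l:strip}, $V[\rho_n]$ is holomorphic for $|\Im x|<\beta$ when $n$ is large. It has mean zero, and it is not zero because $\rho_n\neq1$, while the zero potential has spectral density $1$.
\end{proof}

\section{Resonances defined by complex translation}\label{s:translation}

Following \cite{h-h}, resonances of an analytic potential are often defined as eigenvalues of a complex translate of $H$. We show that this gives the same points as our definition, in the region where it applies. In particular, the resonance-free potentials of Theorems \ref{thm:main} and \ref{thm:strip} have no resonances in this sense either.

\begin{prop}
Suppose $V\in\mcv$ is holomorphic for $|\Im x|<\beta$. Then $R_V$ continues meromorphically to $\{\Im E>-\beta\}$. If $0<t<\beta$ and $\Im E>-t$, then $E$ is a resonance if and only if
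\begin{equation}\label{eq:translated}
-u''+\big(x-it+V(x-it)\big)u=Eu
\end{equation}
has a nonzero solution in $L^2(\Real)$.
\end{prop}

\begin{proof}
For $|\Im\tau|<\beta$ the function $V(\cdot+\tau)$ belongs to $\mcx$. By Lemma \ref{l:lg}, $D(E-\tau;V(\cdot+\tau))$ is holomorphic on the convex set where $|\Im\tau|<\beta$ and $\Im E>\Im\tau$. By (\ref{eq:cov}) it does not depend on $\Re\tau$, so it does not depend on $\tau$. It therefore continues $D(E;V)$ holomorphically to $\{\Im E>-\beta\}$.

Hence $\rho_V(E)=1/\big(\pi D(E)\overline{D(\overline E)}\big)$ is meromorphic for $|\Im E|<\beta$. Since $D$ has no zeros in the closed upper half-plane, Lemma \ref{l:poles} shows that $R_V$ continues and that the resonances are the zeros of $D$.

Equation (\ref{eq:translated}) is (\ref{eq:ode}) with potential $V(\cdot-it)$ and energy $E+it$, where $\Im(E+it)>0$. The corresponding solutions $\psi$ and $\eta$ have Wronskian $D(E)$. Together with their derivatives, they decay faster than any power of $|x|$, at $+\infty$ and $-\infty$ respectively. So if $D(E)=0$, then $\psi$ is an $L^2$ solution.

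Conversely, if $u$ is an $L^2$ solution, the equation shows that $u$ and $u'$ grow at most polynomially. Then $W(u,\psi)=W(u,\eta)=0$. If $u\neq0$, this forces $D(E)=0$.
\end{proof}

\end{document}
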